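# Flexibility of closed 4-forms in dimension eight: quaternionic structures and the systolic constant of $\mathbb{HP}^2$

Claude

*Autonomous unpublished manuscript*

**Abstract.** On a closed 8-manifold, every $Sp(2)Sp(1)$-structure is homotopic to a smooth one whose fundamental 4-form is closed and represents any prescribed class of positive square. We prove this by convex integration. The same method shows that the optimal stable 4-systolic ratio of $\mathbb{HP}^2$ and $\mathbb{CP}^4$ is $14$, as conjectured by Bangert, Katz, Shnider and Weinberger.

## 1. Introduction

Closed manifolds are assumed connected and oriented. For a middle-dimensional cohomology class $a$, we write $a^2$ for its self-intersection number.

### 1.1 Closed quaternionic forms

A *quaternionic form* on an oriented 8-manifold is a 4-form that equals $\frac12(\omega_1^2+\omega_2^2+\omega_3^2)$ in some oriented frame at each point, where the $\omega_i$ are the standard Kähler forms of $\mathbb H^2$. It is the same thing as an $Sp(2)Sp(1)$-structure. It determines a metric, and the structure is quaternion-Kähler when the form is parallel.

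Swann [Sw] proved that in dimensions $12,16,\dots$ the analogous form is parallel as soon as it is closed. In dimension eight this fails, which raises the question of which manifolds carry a closed quaternionic form. The following was known.

- Local solutions are abundant (Bryant; see [CMS]).
- Salamon [S2] found the first compact non-parallel example. Further examples are due to Giovannini (see [CMS]) and to Conti and Madsen [CM]. All of these have infinite fundamental group.
- Gambioli [Ga] described the Wolf spaces $\mathbb{HP}^2$, $\mathrm{Gr}_2(\mathbb C^4)$ and $G_2/SO(4)$ as cohomogeneity-one $SU(3)$-manifolds, with the aim of constructing new special geometries. Using this description, Conti, Madsen and Salamon [CMS] found non-parallel examples on $G_2/SO(4)$. I know of no other simply connected ones.
- Fowdar [Fo] recently showed that a compact example which is Einstein with non-negative scalar curvature is parallel.

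We show that the only obstructions to existence are the obvious ones.

**Theorem A.** *Let $F_0$ be a quaternionic form on a closed 8-manifold $M$, and let $a\in H^4(M;\mathbb R)$ satisfy $a^2>0$. Then $F_0$ is homotopic, through quaternionic forms, to a smooth, closed, non-parallel quaternionic form in the class $a$.*

*Moreover, every closed form $\Omega\in a$ with $\Omega\wedge\Omega>0$ everywhere is a limit of such forms in the sense of currents.*

**Corollary.**

1. *A closed 8-manifold has a closed quaternionic form if and only if it has an $Sp(2)Sp(1)$-structure and $b_4^+>0$.*
2. *Each of the three Wolf spaces has a closed non-parallel quaternionic form in every class of positive square.*
3. *Such forms exist on the simply connected manifolds $\#_k(S^4\times S^4)\,\#\,\#_{k+1}(S^3\times S^5)$ for all $k\ge1$, and on closed manifolds with any prescribed finitely presented fundamental group.*

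*Proof.* Only (3) needs an argument. A stably parallelizable closed 8-manifold with $\chi=0$ is parallelizable [CCV, 1.1], which covers the listed manifolds. Given a group, embed a presentation complex in $\mathbb R^9$ and take the boundary of a regular neighbourhood. This is stably parallelizable and has even $\chi$. Make $\chi=0$ by connected sums with copies of $S^3\times S^5$ and at least one $S^4\times S^4$. ∎

The existence of an $Sp(2)Sp(1)$-structure is a topological question, studied in [CV, CCV].

### 1.2 The systolic constant

Let $\|z\|$ denote the comass of a form, that is, its maximum on orthonormal tuples. The *Wirtinger constant* $\mathrm{Wirt}_n$ is the maximum of $|z\wedge z|/\|z\|^2$ over non-zero $n$-forms on Euclidean $\mathbb R^{2n}$. For a class $a$ on a Riemannian manifold $(X,g)$, let $\|a\|_g$ be the infimum of $\sup_X\|\Omega\|_g$ over closed $\Omega\in a$.

Suppose $X^{2n}$ is closed with $b_n=1$, and let $a$ generate the integral lattice in $H^n(X;\mathbb R)$. By Federer's duality between mass and comass, the stable systole is $\mathrm{stsys}_n(g)=1/\|a\|_g$ (see [BKSW]). Put
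$$\mathrm{SR}_n(X)=\sup_g\ \mathrm{stsys}_n(g)^2/\mathrm{vol}(g).$$

Gromov proved that $\mathrm{SR}_2(\mathbb{CP}^2)=2$. Bangert, Katz, Shnider and Weinberger [BKSW] proved that $\mathrm{Wirt}_4=14$, attained by the Cayley form, and that
$$6\le \mathrm{SR}_4(\mathbb{HP}^2)=\mathrm{SR}_4(\mathbb{CP}^4)\le14 .$$
They conjectured that the value is $14$. They proved this assuming the existence of a compact manifold with holonomy $Spin(7)$ and $b_4=1$. The interval $[6,14]$ is still the bound recorded in [GHK].

**Theorem B.** *Let $n\ge4$ be even, let $X$ be a closed $2n$-manifold, and let $a\in H^n(X;\mathbb R)$. Then*
$$\inf_g\ \|a\|_g^2\,\mathrm{vol}(g)=|a^2|/\mathrm{Wirt}_n .$$
*Hence $\mathrm{SR}_n(X)=\mathrm{Wirt}_n$ whenever $b_n(X)=1$. In particular,*
$$\mathrm{SR}_4(\mathbb{HP}^2)=\mathrm{SR}_4(\mathbb{CP}^4)=\mathrm{SR}_4(G_2/SO(4))=14 .$$

For the Cayley plane the optimal ratio is therefore the algebraic constant $\mathrm{Wirt}_8$, which we do not compute.

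### 1.3 Method

For a covector $\xi\ne0$, a *$\xi$-slice* is an affine subspace $z+\xi\wedge\Lambda^{n-1}$ of the $n$-forms on $\mathbb R^{2n}$. A closed form can oscillate rapidly within a slice. Define $Q$ by $z\wedge z=Q(z)\,\mathrm{vol}$. Then **$Q$ is affine on every slice**. Both theorems come from showing that $Q$ is the only constraint that survives repeated oscillation.

The general ideas of corrugation, iterated convex hulls and laminates are due to Nash [N] and Gromov [Gr]; see also [Sp, MŠ]. The final perturbation is in the spirit of Joyce [J]. The h-principles for closed stable forms in [CN, Ma] concern open orbits. The quaternionic orbit has codimension $19$, and it is not ample because $Q>0$ on it. Sections 5 and 7 overcome these two difficulties.

## 2. Prescribing the square

In Sections 2 and 3, $n$, $X$ and $a$ are as in Theorem B.

**Lemma 2.1.** *Every smooth $2n$-form $\nu$ with $\int_X\nu=a^2$ is a uniform limit of forms $\Omega^2$ with $\Omega\in a$ smooth and closed.*

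*Proof.* Take any $\Omega\in a$ and write $\nu-\Omega^2=d\gamma$. The form $\gamma$ is a finite sum of terms $df\wedge\mu$, where $\mu$ is compactly supported in a chart and $f$ is a coordinate. It suffices to show that, for any closed $\Omega$ and any one such term, $\Omega^2+d(df\wedge\mu)$ is a uniform limit of squares of forms cohomologous to $\Omega$.

Let $\beta$ be the restriction of $\Omega$ to $H=\ker df$. By duality, the map $\Lambda^{n-2}H^*\to\Lambda^{2n-2}H^*$, $\zeta\mapsto\zeta\wedge\beta$, is onto unless $\xi\wedge\beta=0$ for some non-zero $\xi\in H^*$. Such pairs $([\xi],\beta)$ form a manifold of dimension $2n-2+\binom{2n-2}{n-1}$. The bad forms $\beta$ therefore have codimension at least
$$\tbinom{2n-2}{n}-(2n-2)>2n .$$
By Sard's theorem we can avoid them on $\operatorname{supp}\mu$ by adding to $\Omega$ an arbitrarily small exact form with constant coefficients near $\operatorname{supp}\mu$.

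We can now solve $2\,df\wedge\zeta\wedge\Omega=df\wedge\mu$ smoothly, with $\operatorname{supp}\zeta\subset\operatorname{supp}\mu$. Put $\eta=df\wedge\zeta$. Then $(d\eta)^2=0$, so $(\Omega+d\eta)^2=\Omega^2+d(df\wedge\mu)$. ∎

## 3. Proof of Theorem B

For an $n$-form $z$ on $\mathbb R^{2n}$, define
$$v_0(z)=\inf_g\|z\|_g^2\,\frac{\mathrm{vol}_g}{\mathrm{vol}},\qquad v_{k+1}(z)=\inf\sum_jp_j\,v_k(z+\xi\wedge\alpha_j).$$
The first infimum is over inner products. The second is over covectors $\xi$ and finite convex combinations with $\sum p_j\alpha_j=0$.

Each $v_k$ is non-negative, locally bounded and upper semicontinuous, and $v_k(Sz)=|\det S|\,v_k(z)$ for linear substitutions $S$. So $v_k(\Omega)$ is a density on $X$. The $v_k$ decrease to a function $v_\infty$ that is convex on every slice. In particular $v_\infty$ is convex in each coefficient separately, and hence continuous.

**Lemma 3.1.** $v_\infty\le|Q|/\mathrm{Wirt}_n$.

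*Proof.* Write $z=\beta+e^1\wedge\alpha$, where $\alpha$ and $\beta$ involve only $e^2,\dots,e^{2n}$.

Suppose first that $\alpha\neq0$ is decomposable and $\alpha\wedge\beta=0$. We may take $\alpha=e^2\wedge\dots\wedge e^n$. Every monomial of $\beta$ then contains one of $e^2,\dots,e^n$. Multiply these covectors by $\varepsilon^n$, multiply $e^{n+1},\dots,e^{2n}$ by $\varepsilon^{-1}$, and multiply $e^1$ by $\varepsilon^{n-n(n-1)}$. This substitution has determinant one and sends $z$ to $O(\varepsilon)$. Hence $v_0(z)=0$.

Now fix $\beta$ with all its coefficients non-zero. The function $\alpha\mapsto v_\infty(\beta+e^1\wedge\alpha)$ is convex, and rescaling $e^1$ shows that it is a seminorm. If two monomials of degree $n-1$ differ in just one factor, all their linear combinations are decomposable. Any two monomials are linked by a chain of such pairs, and each monomial has non-zero product with $\beta$. So the decomposable solutions of $\alpha\wedge\beta=0$ span that hyperplane, and the seminorm vanishes on it. Thus $v_\infty$ is a constant multiple of $|Q|$ on this slice.

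The same holds with any $e^i$ in place of $e^1$. Consider the dense set on which $Q$ and all coefficients are non-zero. There $v_\infty/|Q|$ is unchanged when one coefficient is altered. Any two points of the set are linked by such alterations, passing through a generic third point. Therefore $v_\infty=c|Q|$ everywhere. Finally, $c\le\inf v_0/|Q|=1/\mathrm{Wirt}_n$. ∎

**Lemma 3.2.** *The number $I_k=\inf_{\Omega\in a}\int_Xv_k(\Omega)$ does not depend on $k$.*

*Proof.* Clearly $I_{k+1}\le I_k$. Fix $\Omega$ and a continuous density $u>v_{k+1}(\Omega)$. By upper semicontinuity, $\int u$ can be taken arbitrarily close to $\int v_{k+1}(\Omega)$.

Work in a chart near a point $m$. Smoothing a step function gives a covector $\xi$ and a smooth 1-periodic $\alpha(s)$ of mean zero with
$$\int_0^1v_k\big(\Omega(m)+\xi\wedge\alpha(s)\big)\,ds<u(m).$$
The same inequality holds for some continuous majorant of $v_k$, and then it holds on a neighbourhood of $m$.

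Let $D$ be a ball in this neighbourhood and let $A$ be a primitive of $\alpha$. Put $\eta=\lambda^{-1}\chi\,A(\lambda\,\xi\cdot x)$, where $\chi\in C_c^\infty(D)$ is a cutoff equal to $1$ on most of $D$. For large $\lambda$ we obtain $\int_Dv_k(\Omega+d\eta)<\int_Du$.

By Vitali's theorem, finitely many disjoint such balls cover $X$ up to arbitrarily small measure. Since $v_k(\Omega)$ is bounded, $I_k\le\int u$. ∎

By monotone convergence and Lemmas 3.1 and 3.2, we have $I_0\le\int|\Omega^2|/\mathrm{Wirt}_n$ for every $\Omega\in a$. Applying Lemma 2.1 to a constant multiple of a volume form gives $I_0\le|a^2|/\mathrm{Wirt}_n$.

Choose $\Omega\in a$ and a continuous density $u>v_0(\Omega)$ with $\int u<I_0+\varepsilon$. Near each point there is a metric $g_0$ with $\|\Omega\|_{g_0}<1$ and $\mathrm{vol}_{g_0}<u$. Fix also a global metric $g_1$ with $\|\Omega\|_{g_1}\le1$. Cover all but $\varepsilon$ of its volume by finitely many disjoint closed balls carrying such metrics $g_0$.

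Use $g_0$ in the balls and $g_1$ outside them. In thin collars use $\chi_0g_0+\chi_1g_1$, with cutoffs satisfying $\max(\chi_0,\chi_1)=1$. Comass decreases when the metric increases, so the resulting metric has $\|a\|_g\le1$ and $\mathrm{vol}(g)<I_0+3\varepsilon$.

The reverse inequality follows by integrating $|\Omega^2|\le\mathrm{Wirt}_n\|\Omega\|_g^2\,\mathrm{vol}_g$. If $b_n=1$, a generator has $a^2=\pm1$ by Poincaré duality. This proves Theorem B. ∎

## 4. Laminates

From now on $n=4$. Let $x^0,\dots,x^3,y^0,\dots,y^3$ be an oriented basis of $(\mathbb R^8)^*$. We often omit wedge signs. For cyclic $(i,j,k)$ put
$$\sigma_i=x^{0i}+x^{jk},\qquad\tau_i=y^{0i}+y^{jk},\qquad\omega_i=\sqrt3\,\sigma_i+\tau_i/\sqrt3 .$$
Our model quaternionic form is
$$q=\tfrac12\sum\omega_i^2=9x^{0123}+y^{0123}+\sum\sigma_i\tau_i .$$
Let $G=GL^+(8,\mathbb R)$ act by substitution. Put $\mathcal O=Gq$ and $Z=\{Q>0\}$, so that $\mathcal O\subset Z$. The intersection of $Z$ with any slice is convex.

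We define spaces $L_k$ of *laminates*, each with a *barycentre* map $b:L_k\to Z$ and a *root* map $\rho:L_k\to\mathcal O$. Let $L_0=\mathcal O$, with $b=\rho=\mathrm{id}$. An element of $L_{k+1}$ is a triple $e=(\xi,\gamma,\mu)$, where

- $\xi$ is a non-zero covector;
- $\gamma:[0,1]\to L_k$ is a path whose barycentres lie in a single $\xi$-slice;
- $\mu$ is a probability measure on $[0,1]$.

Set $b(e)=\int b\gamma\,d\mu$ and $\rho(e)=\rho(\gamma(0))$. Paths carry the compact-open topology and measures the weak topology. The group $G$ acts on $L_k$, and $b$ and $\rho$ are continuous and equivariant.

We embed $L_k$ in $L_{k+1}$ by $e\mapsto(x^0,\text{constant path at }e,\delta_0)$. Write $e\sim e'$ if, in some $L_k$, they are joined by a path with constant barycentre.

**Lemma 4.1.**

(a) *A laminate $(\xi,\gamma,\mu)$ is joined to each $\gamma(u)$ by a path whose barycentres lie in one $\xi$-slice.*

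(b) *If $b(e)=b(e')$, and $e,e'$ are joined by a path $\gamma$ whose barycentres lie in one $\xi$-slice, then $e\sim e'$.*

*Proof.* We have $(\xi,\gamma,\delta_u)\sim\gamma(u)$: shrink $\gamma$ to the constant path by reparametrization, then move $\xi$ to $x^0$ and $\delta_u$ to $\delta_0$. For (a), first move $\mu$ linearly to $\delta_u$. For (b), use the path $(\xi,\gamma,(1-s)\delta_0+s\delta_1)$. ∎

## 5. Laminating forms of positive square

Let $Z^*=\{z\in Z:\ x^0\wedge y^0\wedge z\ne0\}$. Since $Q$ has signature $(35,35)$, we have $Z\simeq S^{34}$. The removed subspace has codimension $15$, so **$Z^*$ is 13-connected**.

**Proposition 5.1.** *There is a continuous map $E_5:Z^*\to L_5$ with $b(E_5(z))=z$ and $E_5(q)\sim q$.*

*Proof.* **Step 1: a ray.** Put
$$\zeta_1=x^0+ix^1,\quad\zeta_2=x^2+ix^3,\quad\zeta_3=y^0-iy^1,\quad\zeta_4=y^2-iy^3 .$$
Then $\sigma_1+\tau_1=\frac i2(\zeta_1\bar\zeta_1+\zeta_2\bar\zeta_2-\zeta_3\bar\zeta_3-\zeta_4\bar\zeta_4)$, and
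$$q=8x^{0123}+\tfrac12(\sigma_1+\tau_1)^2+\operatorname{Re}(\zeta_1\zeta_2\zeta_3\zeta_4).$$
The group $SU(1,2)$ acting on $\zeta_1,\zeta_3,\zeta_4$ fixes the last two terms. Hence, for all $c_3,c_4\in\mathbb C$,
$$q+8x^{23}\big(\tfrac i2\zeta\bar\zeta-x^{01}\big)\in\mathcal O,\qquad \zeta=\sqrt{1+|c_3|^2+|c_4|^2}\,\zeta_1+c_3\zeta_3+c_4\zeta_4. \tag{1}$$
These forms lie in one $x^2$-slice.

Take the loop $(c_3,c_4)=\sqrt{t/8}\,(e^{i\theta},e^{2i\theta})$ with the uniform measure. It defines laminates $E_1(t)\in L_1$, continuous in $t\ge0$, with $E_1(0)\sim q$. Their barycentres are
$$q_t=q+t\,x^{23}(2x^{01}-\tau_1).$$
Each $q_t$ lies in $Z^*$, since it contains the monomial $x^{31}y^{31}$.

**Step 2: a half-space.** Consider the following forms in the seven covectors other than $x^0$:
$$\varphi=x^{123}-x^1\tau_1+x^2\tau_2+x^3\tau_3,\qquad\psi=y^{0123}-x^{23}\tau_1+x^{31}\tau_2+x^{12}\tau_3 .$$
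They are the standard forms of the compact group $G_2$, with $\psi=*\varphi$ for the metric making these covectors orthonormal. We use two standard facts [Br]. The $GL^+(7)$-orbit of $\psi$ is open, with connected stabilizer $G_2$. There is an orthogonal irreducible decomposition
$$\Lambda^3=\mathbb R\varphi\oplus\Lambda^3_7\oplus\Lambda^3_{27},\qquad\Lambda^3_7=\{v\lrcorner\psi\}.$$
We let $GL^+(7)\subset G$ fix $x^0$. Put
$$H=\{\psi+x^0\alpha:\ \langle\alpha,\varphi\rangle>0\},$$
the intersection of $Z$ with the $x^0$-slice through $\psi$.

For $t\ge2$, let $D_t$ multiply $x^0,x^1$ by $\sqrt{t-1}$ and divide $x^2,x^3$ by $\sqrt{t-1}$. Then $D_2=1$ and
$$D_tq_t=\psi+x^0\varphi_t,\qquad\varphi_t=\varphi+8x^{123}+t\kappa,\qquad\kappa=2x^{123}+x^1\tau_1 .$$
No monomial of $\varphi$ occurs in any $v\lrcorner\psi$, and $\langle\kappa,\varphi\rangle=0$. So $\kappa\in\Lambda^3_{27}$, and $\varphi_t=\frac{15}7\varphi+\nu_0+t\kappa$ with a fixed $\nu_0\in\Lambda^3_{27}$.

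The orbit $G_2\kappa$ spans $\Lambda^3_{27}$ and has mean zero. So there are finitely many $g_j\in G_2$ such that $0$ is interior to the convex hull of the $g_j\kappa$. Choose positive weights $p_j$ of sum one with $\sum p_jg_j\kappa=0$. The linear map $p\mapsto(\sum p_j,\sum p_jg_j\kappa)$ is onto $\mathbb R\oplus\Lambda^3_{27}$. Hence, for some $\varepsilon>0$, there are continuous positive weights $p_j(\kappa',\nu')$ of sum one such that
$$\sum p_j\,g_j\kappa'=\nu'\qquad\text{for all }\kappa',\nu'\in\Lambda^3_{27}\text{ with }|\kappa'-\kappa|\le\varepsilon,\ |\nu'|\le\varepsilon .$$
Fix a path $g(u)$ in $G_2$ with $g(0)=1$ and $g(u_j)=g_j$.

Every $z\in H$ can be written uniquely as
$$z=P_{c,v}\big(\psi+x^0(\tfrac{15}7\varphi+\nu)\big),\qquad c>0,\quad v\in\mathbb R^7,\quad\nu\in\Lambda^3_{27}.$$
Here $P_{c,v}$ sends $x^0$ to $cx^0$ and each other basis covector $\xi$ to $\xi+\xi(v)x^0$. Thus $P_{c,v}(\psi+x^0\alpha)=\psi+x^0(c\alpha+v\lrcorner\psi)$.

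Put $t=2+(|\nu|+|\nu_0|)/\varepsilon$ and $p_j=p_j(\kappa+\nu_0/t,\ \nu/t)$. Then
$$E_2(z)=P_{c,v}\Big(x^0,\ u\mapsto g(u)D_tE_1(t),\ \sum p_j\delta_{u_j}\Big)$$
defines a continuous map $E_2:H\to L_2$ with $b(E_2(z))=z$.

By Lemma 4.1(a), $E_2(z)$ is joined to $P_{c,v}D_tE_1(t)$. Moving $(c,v,t)$ to $(1,0,2)$ joins this to $E_1(2)$. All barycentres along the way lie in $H$. Taking $z=q_2$, Lemma 4.1(b) gives
$$E_2(q_2)\sim E_1(2). \tag{2}$$

**Step 3: all of $Z^*$.** Put
$$\psi_0=0,\qquad\psi_1=y^{0123},\qquad\psi_2=\psi_1-x^{23}\tau_1,\qquad\psi_3=\psi=\psi_2+x^1(x^2\tau_3-x^3\tau_2).$$
For $k=1,2,3$, let $R_k=R_k(\theta_k)$ be the rotation through $\theta_k\in[0,2\pi]$ in the plane $(y^3,x^1)$, $(x^3,x^1)$, $(x^2,x^3)$ respectively. Let $\xi_1=y^0$, $\xi_2=x^2$ and $\xi_3=x^1$. Then $R_k\psi_k-\psi_{k-1}$ is divisible by $\xi_k$ and has mean zero in $\theta_k$.

Write $z\in Z^*$ as $\beta+x^0\alpha$, with $\alpha$ and $\beta$ free of $x^0$. Thus $y^0\wedge\beta\ne0$. For a large absolute constant $C$, set
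$$\beta_k=\beta+C|\beta|\,R_1\cdots R_k\psi_k,\qquad\tilde\xi_k=R_1\cdots R_{k-1}\xi_k .$$
Then $\tilde\xi_k\wedge\beta_{k-1}\ne0$. For $k=1$ this is the hypothesis on $z$. For $k=2,3$ it holds because $\xi_k\wedge\psi_{k-1}\neq0$ and $C$ is large.

Using the seven-dimensional Hodge star, define $\alpha_0=\alpha$ and
$$\alpha_k=\alpha_{k-1}-\frac{*\big(\alpha_{k-1}\wedge(\beta_k-\beta_{k-1})\big)}{|\tilde\xi_k\wedge\beta_{k-1}|^2}\ \tilde\xi_k\wedge*(\tilde\xi_k\wedge\beta_{k-1}),\qquad z_k=\beta_k+x^0\alpha_k .$$
The difference $z_k-z_{k-1}$ is divisible by $\tilde\xi_k$ and has mean zero in $\theta_k$. Since $\tilde\xi_k\wedge\beta_k=\tilde\xi_k\wedge\beta_{k-1}$, we also have $\alpha_k\wedge\beta_k=\alpha_{k-1}\wedge\beta_{k-1}$. Hence $Q(z_k)=Q(z)>0$.

For large $C$, the form $(C|\beta|)^{-1}(R_1R_2R_3)^{-1}\beta_3$ is uniformly close to $\psi$. A local section of the open orbit then gives a continuous $S=S(z,\theta)\in GL^+(7)$ with $\beta_3=S\psi$. Thus $S^{-1}z_3\in H$. Define
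$$e_3=S\,E_2(S^{-1}z_3),\qquad e_{k-1}=(\tilde\xi_k,\ \theta_k\mapsto e_k,\ \text{uniform measure}),\qquad E_5(z)=e_0 .$$
Then $b(e_k)=z_k$, and $E_5$ is continuous.

**Step 4: $E_5(q)\sim q$.** Apply Step 3 to $z=q_2$, for which $\beta=\psi$. Evaluate all the $z_k$ and $e_k$ at $\theta=0$. Let $z_s$, $0\le s\le3$, be the polygon with vertices $z_k$.

Along this polygon $Q$ is constant, and the part of $z_s$ free of $x^0$ is $\sum c_k(\psi_k-\psi_{k-1})$ with all $c_k>0$. Such a form is obtained from $\psi$ by a positive diagonal substitution. Since $G_2$ is connected, we can write it as $S_s\psi$ for a path $S_s$ in $GL^+(7)$ from $1$ to $S(q_2,0)$.

The laminates $e'_s=S_sE_2(S_s^{-1}z_s)$ have barycentre $z_s$, and they satisfy $e'_0=E_2(q_2)$ and $e'_3=e_3$. Suppose $e_k\sim e'_k$. Then $e_{k-1}$ is joined successively to $e_k$, $e'_k$ and $e'_{k-1}$, with all barycentres in one $\xi_k$-slice. So $e_{k-1}\sim e'_{k-1}$ by Lemma 4.1. By downward induction and (2),
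$$E_5(q_2)\sim E_2(q_2)\sim E_1(2).$$

Finally, follow $E_5(q_t)$ from $t=0$ to $t=2$, pass to $E_1(2)$, and follow $E_1(t)$ back to $t=0$. All barycentres on this path lie in one $x^2$-slice. Lemma 4.1(b) gives $E_5(q)\sim E_1(0)\sim q$. ∎

## 6. Approximate solutions

For $e\in L_0$ put $\operatorname{supp}e=\operatorname{hull}e=\{e\}$. For $e=(\xi,\gamma,\mu)$ put
$$\operatorname{supp}e=\bigcup_u\operatorname{supp}\gamma(u),\qquad\operatorname{hull}e=\operatorname{conv}\big(b\gamma[0,1]\big)\cup\bigcup_u\operatorname{hull}\gamma(u).$$
Over a compact set of laminates, the supports fill a compact subset of $\mathcal O$ and the hulls fill a compact subset of $Z$.

**Lemma 6.1.** *Let $B_0\subset\operatorname{int}B$ be closed balls in $\mathbb R^8$, let $x\mapsto e_x$ be a continuous map $B\to L_k$, and let $\varepsilon>0$. Then there are a smooth 3-form $\eta$, compactly supported in $\operatorname{int}B$ with $|\eta|<\varepsilon$, and a continuous map $F:B_0\to\mathcal O$ such that:*

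1. *$b(e_x)+d\eta(x)$ is within $\varepsilon$ of $\operatorname{hull}e_x$ on $B$, and within $\varepsilon$ of $F(x)$ on $B_0$;*
2. *$F$ is homotopic to $x\mapsto\rho(e_x)$ through maps whose value at each $x$ lies in $\operatorname{supp}e_x$.*

*Proof.* The case $k=0$ is trivial. Otherwise write $e_x=(\xi_x,\gamma_x,\mu_x)$ and choose an intermediate ball $B_1$. Put $z(x,\mu)=\int b\gamma_x\,d\mu$.

It suffices to find a small $\eta$ and a continuous family of measures $\mu'_x$, equal to Dirac masses $\delta_{u(x)}$ on $B_1$, such that $z(x,\mu_x)+d\eta$ is uniformly close to $z(x,\mu'_x)$. We then apply induction to $x\mapsto\gamma_x(u(x))$ on $B_1$. The roots $\rho(\gamma_x(su(x)))$, $0\le s\le1$, complete the homotopy.

Normalize $|\xi_x|=1$ and write $b\gamma_x(u)=b\gamma_x(0)+\xi_x\wedge\alpha(x,u)$ with $\alpha$ continuous. Fix $\varepsilon'>0$. Cover $B_1$ by finitely many open sets $U_i\subset\operatorname{int}B$, with multiplicity bounded by an absolute constant, on each of which $\xi_x$ is within $\varepsilon'$ of a constant covector $\xi_i$. Choose cutoffs $\chi_i\in C_c^\infty(U_i)$ such that the sets $\{\chi_i=1\}$ cover $B_1$. We treat the $U_i$ in turn, writing $\mu_x$ for the current family of measures.

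The quantile function of $\mu_x$ is monotone and depends continuously on $x$ in $L^1(0,1)$. Let $\tau(x,s)$ be its average over $[(1-h)s,\ (1-h)s+h]$, extended to an even 2-periodic function of $s$. Then $\tau$ is continuous, and $\tau(x,\cdot)\equiv u$ whenever $\mu_x=\delta_u$. By monotonicity, $\tau(x,\cdot)$ converges to the quantile function in $L^1$ as $h\to0$, uniformly in $x$.

For small $h$, the function
$$\alpha(x,\tau(x,s))-\int\alpha(x,\cdot)\,d\mu_x$$
therefore has mean in $s$ smaller than $\varepsilon'$. So it is within $2\varepsilon'$ of $\partial_sA(x,s)$ for some smooth $A$ periodic in $s$. For large $\lambda$ put
$$\eta_i=\lambda^{-1}\chi_i\,A(x,\lambda\,\xi_i\cdot x),\qquad\mu_x^{\rm new}=(1-\chi_i)\mu_x+\chi_i\,\delta_{\tau(x,\lambda\xi_i\cdot x)} .$$
The error $z(x,\mu_x)+d\eta_i-z(x,\mu^{\rm new}_x)$ is supported in $U_i$. It is at most $C\varepsilon'$, where $C$ depends only on $\sup|\alpha|$. The new measure is a Dirac mass wherever the old one was, and wherever $\chi_i=1$.

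After all the steps the measures are Dirac masses on $B_1$. By bounded multiplicity, the total error is $O(\varepsilon')$. ∎

Write $|\cdot|_F$ for the norm defined by a quaternionic form $F$. On $\mathbb R^8$ we now use the norm defined by $q$.

**Proposition 6.2.** *Let $\Omega$ be a smooth closed 4-form on $M$ with $\Omega^2>0$, and let $F_0$ be a quaternionic form. For every $\delta>0$ there are a smooth 3-form $\eta$, as $C^0$-small as we wish, and a smooth quaternionic form $F$ homotopic to $F_0$ with $|\Omega+d\eta-F|_F<\delta$.*

*Proof.* Fix a path from $q$ to $E_5(q)$ with constant barycentre, in some $L_k$. For small $\delta$, define $E^\delta:Z^*\to L_k$ according to $r=|z-q|$:

- for $r\le\delta$, it is the trivial laminate $q$;
- for $\delta\le r\le2\delta$, it runs through the fixed path;
- for $2\delta\le r\le4\delta$, it is $E_5\big(q+(2-4\delta/r)(z-q)\big)$;
- for $r\ge4\delta$, it is $E_5(z)$.

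Thus $bE^\delta(z)=z$ for $r\ge4\delta$. For $r\le4\delta$ we have $|bE^\delta(z)-z|\le4\delta$, and $E^\delta(z)$ lies in a compact set independent of $\delta$.

We argue by induction over a finite cover of $M$ by closed coordinate balls. Suppose that $\Omega^2>0$ everywhere and that $|\Omega-F|_F<\delta$ on a closed set $Y$. Let $B_0$ be the next ball, and let $B$ be a slightly larger one. We claim that the same can be achieved on $Y\cup B_0$, with $\delta$ replaced by $C\delta$ for an absolute constant $C$. Since the initial $\delta$ is arbitrary, this proves the proposition.

On $B$ write $F=Sq$ with $S:B\to G$ smooth, and put $f=S^{-1}\Omega$. The complement of $Z^*$ in $Z$ has codimension $15>8$. After adding to $\Omega$ a small generic exact form that is constant on $B$, we may therefore assume $f(B)\subset Z^*$. Apply Lemma 6.1 to $e_x=S(x)E^\delta(f(x))$, with $\varepsilon$ very small, to obtain $\eta$ and $F'$.

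The discrepancy $\Omega(x)-b(e_x)$ vanishes unless $|f(x)-q|\le4\delta$. In that case, read in the frame $S(x)$, it has size at most $4\delta$, while the hull and support of $e_x$ lie in fixed compact subsets of $Z$ and $\mathcal O$. Hence $(\Omega+d\eta)^2>0$ everywhere, and $|\Omega+d\eta-F'|_{F'}<C\delta$ on $B_0$. On $Y\cap B$ we have $\operatorname{hull}e_x=\{F(x)\}$. So $|d\eta|<\varepsilon$ there, and $F'=F$ on $Y\cap B_0$.

It remains to check the homotopy class. The map $f$ sends a polyhedral neighbourhood of $Y\cap B$ into the $\delta$-ball about $q$. Since $Z^*$ is 13-connected, $f$ is homotopic relative to this neighbourhood to a map into that ball. Composing with $\rho E^\delta$ shows that $x\mapsto\rho(e_x)$ is homotopic to $F$ relative to $Y\cap B$. Hence $F'$ is homotopic to $F|_{B_0}$ relative to $Y\cap B_0$. By homotopy extension, $F'$ extends to a quaternionic form on $M$ that is homotopic to $F$ and equal to $F$ on $Y$. The inequalities are strict, so we may smooth it. ∎

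## 7. Exact solutions

**Proposition 7.1.** *There is an absolute constant $\delta_0>0$ with the following property. Let $F$ be a smooth quaternionic form on $M$, and let $\Omega$ be a smooth closed form with $|\Omega-F|_F<\delta_0$. Then $\Omega$ is a limit, as a current, of smooth closed non-parallel quaternionic forms that are cohomologous to $\Omega$ and homotopic to $F$.*

Theorem A follows from Lemma 2.1, applied to a volume form, together with Propositions 6.2 and 7.1.

### 7.1 A periodic problem

The stabilizer of $q$ is $K=Sp(2)Sp(1)$. Under $K$ the self-dual 4-forms decompose into irreducible modules [S1]:
$$\Lambda^4_+=\mathbb Rq\oplus\mathfrak{so}(8)q\oplus N_5\oplus N_{14}.$$
Here $N_5$ consists of the forms $\sum c_{ij}\omega_i\omega_j$ with $(c_{ij})$ symmetric and traceless. The module $N_{14}$ consists of the $Sp(1)$-invariant self-dual forms orthogonal to $q$. Applying traceless symmetric matrices to $q$ gives all of $\Lambda^4_-$. Therefore
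$$T:=T_q\mathcal O\supset\Lambda^4_-,\qquad N:=T^\perp=N_5\oplus N_{14}\subset\Lambda^4_+ .$$

Orbits of real algebraic groups are embedded submanifolds. So near $q$ the orbit $\mathcal O$ is the zero set of a $K$-equivariant map
$$\Psi(q+w)=w_N-h(w_T),$$
where $h$ is smooth, takes values in $N$, and vanishes to second order at $0$.

**Lemma 7.2.** *There is $c>0$ and a 3-form $A(S,z,r,\nu;\theta)$ on the torus $\theta\in\mathbb R^8/2\pi\mathbb Z^8$ with the following properties. It is defined and smooth in all variables for $(S,z,r,\nu)\in G\times\Lambda^4\times\mathbb R\times N$ with $|S-1|,|z-q|,|r|,|\nu|\le c$. It vanishes when $r=0$, and*
$$\Psi(z+S\,d_\theta A)=\Psi(z)-r^2\nu\qquad\text{for all }\theta .$$

*Proof.* Consider the $K$-invariant set of vectors $D^2\Psi_q(v,v)$, where $v\in T$ is divisible by a non-zero covector. The curve (1) with $(c_3,c_4)=(s,0)$ shows that this set contains a non-zero multiple of $(x^{0123}-x^{23}y^{01})_N$. That vector has non-zero inner product with both
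$$\omega_1^2-\omega_2^2\in N_5\qquad\text{and}\qquad(x^{01}-x^{23})(y^{01}-y^{23})\in N_{14}.$$
So the set spans $N$. Every $K$-orbit in $N$ has mean zero, so the set spans $N$ positively.

Choose finitely many $v_j=\xi_j\wedge\alpha_j\in T$ such that the vectors $D^2\Psi_q(v_j,v_j)$ span $N$ positively. For $\xi\ne0$ the projection $\xi\wedge\Lambda^3\to\Lambda^4_+$ is an isomorphism, because both spaces have dimension $35$ and $Q$ vanishes on the first. So $\xi\wedge\Lambda^3\to N$ is onto. We may therefore perturb and rescale so that the $\xi_j$ are integral and pairwise non-proportional. For the same reason, the $\alpha_j$ extend to smooth functions of $(S,z)$ near $(1,q)$ with $D\Psi_z\big(S(\xi_j\wedge\alpha_j)\big)=0$.

We seek
$$A=r\sum_jt_j\,\alpha_j\sin(\xi_j\cdot\theta)+r^2d^*f,$$
with $t_j\in\mathbb R$ and $f\in C^{2,1/2}(T^8,N)$ of mean zero. By Taylor's formula,
$$r^{-2}\big(\Psi(z+S\,dA)-\Psi(z)\big)+\nu\ \in\ C^{0,1/2}(T^8,N)$$
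extends smoothly across $r=0$. For self-dual $f$ we have $(dd^*f)_+=\frac12\Delta f$. So the value of this expression at $(S,z,r,\nu)=(1,q,0,0)$ is
$$\tfrac12\Delta f+\tfrac12D^2\Psi_q(w,w),\qquad w=\sum t_jv_j\cos(\xi_j\cdot\theta).$$
Its mean is $\frac14\sum t_j^2D^2\Psi_q(v_j,v_j)$.

Choose all $t_j>0$ so that the mean vanishes, and then choose $f$ so that the whole expression vanishes. The derivative of the mean with respect to $t$ is onto $N$. After restricting $t$ to a suitable 19-dimensional affine subspace, the derivative in $(t,f)$ is an isomorphism, and the implicit function theorem applies.

The equation is elliptic in $f$, so the solutions are smooth. By elliptic regularity the linearizations are invertible in all higher Hölder spaces. The implicit function theorem in those spaces gives smooth dependence on the parameters. ∎

In particular $|S\,d_\theta A|\le C_0|r|$ for an absolute constant $C_0$. We fix a small absolute constant $r>0$, whose size is determined below, and then take $\delta_0>0$ much smaller than $cr^2$. By equivariance, every quaternionic form $F$ has fibrewise versions of $T$, $N$, $h$ and $\Psi$. We denote the last by $\Psi_F$.

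### 7.2 An error of size $\lambda^{-1}$

Let $g$ be the metric of $F$. Adding an arbitrarily small exact form to $\Omega$, we may assume that $\Psi_F(\Omega)\ne0$ at some point $m_0$.

For $s$ in a small closed ball $D\subset H^4(M;\mathbb R)$ about zero, let $\Omega^s$ be $\Omega$ plus the harmonic representative of $s$. We keep $|\Omega^s-F|_F<\delta_0$. Then $\nu=r^{-2}\Psi_F(\Omega^s)$ satisfies $|\nu|\le c$. All estimates below are uniform in $s$.

Triangulate $M$ finely with $m_0$ as a vertex. The open vertex stars of the barycentric subdivision fall into nine families, each consisting of disjoint sets. Number the families so that the star of $m_0$ is in the ninth. Choose functions $\chi_U\in C_c^\infty(U)$, one for each star $U$, with $\sum\chi_U^2=1$.

On each $U$ choose coordinates $u$ and a coframe in which $F=q$. Since the triangulation is fine, we can arrange that the change of coframe $S$ from $du$ to this coframe satisfies $|S-1|\le c$. On the star of $m_0$, centre the coordinates at $m_0$.

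For large $\lambda$, define $\Omega_0=\Omega^s$ and
$$\Omega_i=\Omega_{i-1}+\sum_{U\text{ in family }i}d\Big[\lambda^{-i}A\big(S,\Omega_{i-1},r\chi_U,\nu;\lambda^iu\big)\Big],\qquad i=1,\dots,9 .$$
Here $\Omega_{i-1}$ and $\nu$ are read in the adapted coframe, and $A$ is read in the coframe $du$.

By induction, $|\nabla^j\Omega_i|\le C_j\lambda^{ij}$. Derivatives falling on the first four arguments of $A$ therefore contribute $O(\lambda^{-1})$, so on $U$ we have
$$\Omega_i=\Omega_{i-1}+S\,d_\theta A+O(\lambda^{-1}).$$
Hence $|\Omega_i-F|_F\le\delta_0+9C_0r+O(\lambda^{-1})$, which is less than $c$ if $r$ is small. By Lemma 7.2,
$$\Psi_F(\Omega_9)=\Psi_F(\Omega^s)-r^2\sum\chi_U^2\,\nu+O(\lambda^{-1})=O(\lambda^{-1}).$$

Put $e=\Psi_F(\Omega_9)$, $F'=\Omega_9-e$ and $\ell=\lambda^{-9}$. Then $\Psi_F(F')=0$, so $F'$ is a smooth quaternionic form. Its metric $g'$ satisfies $|g'-g|_g\le C_1r$ for an absolute constant $C_1$, and
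$$|e|\le C\lambda^{-1},\qquad|\nabla^jF'|+|\nabla^je|\le C_j\ell^{-j}. \tag{3}$$

### 7.3 Removing the error

Take $p=144$. Using the metric $g$, define
$$\|w\|_*=\|w\|_{C^0}+\ell\|\nabla w\|_{C^0}+\ell^{3/2}[\nabla w]_{1/2}+\ell^{-8/p}\|w\|_{L^p}.$$
Since $\ell^{-8/p}=\lambda^{1/2}$, the bounds (3) and interpolation between $C^0$ and $C^3$ give
$$\|e\|_*\le C\lambda^{-1/2}. \tag{4}$$

A $g'$-self-dual form $f$ has a $g'$-Hodge decomposition $f=f_0+d\alpha+*d\alpha$ with $f_0$ harmonic. Put $\mathcal Rf=f_0+2\,d\alpha$. This form is closed, its $g'$-self-dual part is $f$, and $\|\mathcal Rf\|_{L^2(g')}\le\sqrt2\,\|f\|_{L^2(g')}$.

**Lemma 7.3.** *If $r$ is smaller than an absolute constant, then $\|\mathcal Rf\|_*\le C\|f\|_*$, with $C$ independent of $\lambda$ and $s$.*

*Proof.* For 4-forms we have $d^*w=2d^*w_++*dw$. The Calderón–Zygmund estimate for $d+d^*$ on $\mathbb R^8$ therefore gives, for compactly supported $w$,
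$$\|w\|_{L^p}\le C_p\big(\|w_+\|_{L^p}+\|dw\|_{W^{-1,p}}+\|w\|_{W^{-1,p}}\big).$$

Let $w$ now be closed on $M$. Apply this estimate to the pieces $\chi w$, for a partition of unity of absolutely bounded multiplicity, in charts where $g$ is so nearly Euclidean that the error in $w_+$ is absorbed. The terms $d(\chi w)=d\chi\wedge w$ are of lower order. Since $L^p\subset W^{-1,p}$ is compact, we obtain
$$\|w\|_{L^p}\le C_2\|w_{+,g}\|_{L^p}+C(g)\|w\|_{L^2},$$
where **$C_2$ is absolute**.

The self-dual parts of $w$ for $g$ and $g'$ differ by at most an absolute multiple of $r|w|$. For small $r$ this difference is absorbed into the left side. This is our last condition on $r$. Taking $w=\mathcal Rf$ and using the $L^2$ bound gives $\|\mathcal Rf\|_{L^p}\le C\|f\|_{L^p}$.

Finally, $(d+d^*)w=2d^*f$ for the metric $g'$. By (3), this system has uniformly bounded smooth coefficients after rescaling balls of radius $2\ell$ to fixed size. The interior Schauder estimate bounds the first three terms of $\|w\|_*$ by $C(\|f\|_*+\ell^{-8/p}\|w\|_{L^p})$. ∎

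Now let $T$, $N$ and $h$ refer to $F'$. For a section $f$ of $N$ we have $(\mathcal Rf)_N=f$ and $(\mathcal Rf)_T=(\mathcal Rf)_-$. So the closed form
$$\widehat\Omega=\Omega_9+\mathcal Rf=F'+e+\mathcal Rf$$
is quaternionic provided that
$$f=-e_N+h\big(e_T+(\mathcal Rf)_-\big). \tag{5}$$

The map $h$ vanishes to second order, so by (3),
$$\|h(w)-h(w')\|_*\le C(\|w\|_*+\|w'\|_*)\|w-w'\|_*$$
for small $w,w'$. By (4) and Lemma 7.3, for large $\lambda$ the right side of (5) is a contraction on a ball of radius $O(\lambda^{-1/2})$. This gives a $C^{1,1/2}$ solution with $\|\mathcal Rf\|_*=O(\lambda^{-1/2})$.

**Smoothness.** The form $w=(\mathcal Rf)_-$ satisfies
$$d\big(w-e_N+h(e_T+w)\big)=0 .$$
This is a smooth quasilinear first-order system. Its symbol is injective, because $\xi\wedge\cdot$ is injective on $\Lambda^4_-$ and $Dh$ is small. Elliptic regularity shows that $w$ is smooth, and hence so are $f$ and $\widehat\Omega$.

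**Cohomology class.** For fixed $\lambda$, the data of (5) depend continuously on $s$. This includes $\mathcal R$, since the space of harmonic forms has constant dimension. So the solution depends continuously on $s$. We have
$$[\widehat\Omega]=[\Omega]+s+[\mathcal Rf],\qquad[\mathcal Rf]=O(\lambda^{-1/2}).$$
Brouwer's theorem, applied to $s\mapsto-[\mathcal Rf]$ on $D$, gives $s=O(\lambda^{-1/2})$ with $[\widehat\Omega]=[\Omega]$.

**Homotopy class and convergence.** The form $\widehat\Omega$ lies in the local graph describing the orbit near $F$, so it is homotopic to $F$. Also $\widehat\Omega-\Omega=d\big(O(\lambda^{-1})\big)+O(\lambda^{-1/2})$, which tends to zero as a current.

**The form is not parallel for large $\lambda$.** Near $m_0$ only one cutoff is non-zero, and it belongs to the ninth family. So the coefficients of $\widehat\Omega$ at $u=\ell\theta$ converge in $C^1_{\rm loc}$, as $\lambda\to\infty$, to those of a periodic quaternionic form
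$$\Omega_\infty=\Omega(m_0)+d_\theta A .$$

Suppose $\widehat\Omega$ were parallel along a sequence $\lambda\to\infty$. Then $\Omega_\infty$ would be a quaternion-Kähler structure on $T^8$. Such a structure is Einstein, and the first Pontryagin form of its rank-three bundle $\langle\omega_1,\omega_2,\omega_3\rangle$ is a non-zero constant times $\mathrm{scal}^2\,\Omega_\infty$ [S1]. This bundle is trivial, because $\Omega_\infty$ is homotopic to a constant structure. So the metric is Ricci-flat.

By Bochner's theorem the harmonic 1-forms then give a parallel coframe, in which $\Omega_\infty$ has constant coefficients. Hence the class $[\Omega_\infty]\in\Lambda^4H^1(T^8)$ lies in $\mathcal O$. But this class is $\Omega(m_0)$, and $\Psi_F(\Omega(m_0))\ne0$. This contradiction completes the proof of Proposition 7.1, and with it the proof of Theorem A. ∎
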